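\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bP}{\mathbb P}\newcommand{\bT}{\mathbb T}
\newcommand{\sD}{\mathcal D}\newcommand{\sG}{\mathcal G}\newcommand{\sI}{\mathcal I}\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}\newcommand{\sM}{\mathcal M}\newcommand{\sN}{\mathcal N}\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}\newcommand{\sX}{\mathcal X}\newcommand{\sY}{\mathcal Y}
\newcommand{\CM}{\lambda_{\mathrm{CM}}}\newcommand{\Ch}{\lambda_{\mathrm{Ch}}}
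\newcommand{\gh}{\gamma_{\mathrm{hor}}}\newcommand{\gv}{\gamma_{\mathrm{ver}}}
\DeclareMathOperator{\DF}{DF}\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\coeff}{coeff}

\title{On the projectivity of K-moduli spaces in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the CM line bundle is ample on every proper moduli space of uniformly K-polystable polarized pairs in characteristic $p>0$ or over $\bZ$, provided that the pairs have no inseparable nodes, which is automatic for $p>2$. The dimension and the polarization are arbitrary, and the pairs may be non-normal and have infinite automorphism groups. If the stabilizers are finite, the moduli space is projective even when inseparable nodes occur. The projectivity of proper subspaces of the moduli space of stable surfaces for $p>5$ is a special case.
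\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}

Patakfalvi \cite{Pat17} proved that every proper subspace of the moduli space of stable surfaces in characteristic $p>5$ is projective. The scope of this theorem is limited in three ways:
\begin{enumerate}
\item the dimension is $2$ and $p>5$, since the proof uses the minimal model program for threefolds and the classification of surface singularities;
\item the polarization is the canonical one;
\item the automorphism groups are finite.
\end{enumerate}
We remove all three restrictions. The condition that replaces stability in the sense of Koll\'ar and Shepherd-Barron is uniform K-polystability. The definitions are in Section~\ref{sec:defs}.

\begin{notation}\label{not:main}
Let $S$ be the spectrum of an algebraically closed field of characteristic $p>0$, or a scheme of finite type over $\bZ$. Let $\sM=[U/\GL_r]$ be a stack of finite type over $S$ with an adequate moduli space $M$ \cite{Alp14}. That is, $M$ is an algebraic space, $U\to M$ is affine, and $\sO_M$ is the sheaf of invariants. For example, $M$ can be the coarse moduli space if $\sM$ has finite diagonal. Assume that $\sM$ carries a family of polarized pairs, and that each isomorphism class of polarized pairs occurs over only finitely many geometric points of $M$.
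\end{notation}

\begin{theorem}\label{thm:main}
In the situation of Notation~\ref{not:main}, assume the following for every geometric point $x$ of $M$ of positive characteristic. All pairs over $x$ are K-semistable, and the pair at the closed point of $\sM_x$ is uniformly K-polystable with respect to a maximal torus of its stabilizer. Let $M'\subseteq M$ be a closed subspace that is proper over $S$.
\begin{enumerate}
\item If the pairs have no inseparable nodes, then the CM line bundle descends to a $\bQ$-line bundle on $M$ that is ample on $M'$ over $S$. In particular, $M'$ is a projective scheme over $S$.
\item If the stabilizers of $\sM$ are finite, then $M'$ is a projective scheme over $S$, with no condition on the nodes.
\end{enumerate}
\end{theorem}

The condition on nodes holds if $2$ is invertible on $S$ or if the pairs are normal. Example~\ref{ex:two} shows that the ampleness in (1) fails without it.

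Stable pairs are uniformly K-stable in every characteristic. So are smooth polarized varieties with numerically trivial canonical class, and log Fano pairs with $\alpha$-invariant greater than $n/(n+1)$; see Proposition~\ref{prop:alpha}. The first of these cases recovers and extends \cite[Thm 1.1]{Pat17}.

\begin{corollary}\label{cor:stable}
In the situation of Notation~\ref{not:main}, assume that $\sM$ has finite diagonal and parametrizes stable pairs of any dimension, polarized by a multiple of $K+\Delta$. Then every closed subspace of $M$ that is proper over $S$ is projective over $S$. This applies in particular to the moduli space of stable surfaces of fixed volume over $\bZ[1/30]$.
\end{corollary}

The main ingredient is the following inequality. The twists $X_\xi$ and the non-negative number $J(X/C)$, which measures the Harder--Narasimhan filtration of the family, are defined in Section~\ref{sec:semipos}.

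\begin{theorem}\label{thm:curve}
Let $X\to C$ be a family of polarized pairs over a smooth projective curve in characteristic $p>0$, with a fiberwise action of a torus $\bT$. Assume that the geometric generic fiber is K-semistable, and uniformly K-polystable with respect to $\bT$ with constant $\sigma$. Then
\[
\deg\CM\ \geq\ \sigma\inf_\xi J(X_\xi/C).
\]
\end{theorem}

We do not prove that any moduli space is proper, and we do not treat non-proper subspaces or base fields of characteristic $0$. We also do not know whether the word ``uniformly'' can be removed from Theorem~\ref{thm:main}, or whether $M'$ is projective when inseparable nodes and infinite stabilizers occur together.

\subsection{Historical overview}

Koll\'ar \cite{Kol90} showed how to deduce the projectivity of a proper moduli space from the semi-positivity of direct images. In characteristic $0$ this was carried out for stable varieties by Fujino \cite{Fuj18}, and for stable pairs by Kov\'acs and Patakfalvi \cite{KP17}. Patakfalvi and Xu \cite{PX17} proved that the CM line bundle is ample on these spaces. For other polarizations some hypothesis is necessary, as moduli spaces of polarized manifolds need not be quasi-projective \cite{Kol06}.

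Still in characteristic $0$, the positivity of the CM line bundle was proved for uniformly K-stable Fano varieties by Codogni and Patakfalvi \cite{CP21}. Xu and Zhuang \cite{XZ20} allowed reductive automorphism groups, and Hattori \cite{Hat23} treated specially K-stable polarized varieties. Theorem~\ref{thm:main} is the analogue of the theorem of Xu and Zhuang for arbitrary polarizations in positive and mixed characteristic.

In characteristic $p$, sharply $F$-pure canonically polarized varieties were treated in \cite{Pat14}, and stable surfaces with $p>5$ in \cite{Pat17}. The moduli stack of stable surfaces is separated and of finite type over $\bZ[1/30]$, with finite diagonal \cite[Cor 10.2]{BMP23}. It is proper if locally stable reduction holds \cite{ABP24}.

We use several ideas from earlier work. Reading the Harder--Narasimhan filtration of a family as a degeneration of its fiber comes from \cite{CP21,XZ20}, and twisting families by a torus comes from \cite{XZ20}. The language of functions on valuations is that of Boucksom and Jonsson \cite{BJ22}. Theorem~\ref{thm:approx} is a characteristic $p$ relative of Trusiani's special Fujita approximations \cite{Tru26}, which are constructed in characteristic $0$ from resolutions and multiplier ideals. We replace these tools by the Frobenius trace and by a description of log discrepancies through logarithmic forms, modeled on Temkin's K\"ahler seminorm \cite{Tem16}.

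\subsection{Basic definitions}\label{sec:defs}

\begin{definition}
A \emph{polarized pair} $(Y,\Delta;L)$ over an algebraically closed field consists of a connected, projective, demi-normal scheme $Y$ of dimension $n\geq1$, an ample line bundle $L$, and an effective $\bQ$-divisor $\Delta$. We require that no component of $\Delta$ lies in the singular locus and that $K_Y+\Delta$ is $\bQ$-Cartier. Set $\mu=(K_Y+\Delta)\cdot L^{n-1}/L^n$.

We write $(Y_a,\Delta_a)$ for the components of the normalization, where $\Delta_a$ includes the conductor. The pair is \emph{stable} if all $(Y_a,\Delta_a)$ are log canonical and $K_Y+\Delta$ is ample. A node of $Y$ is \emph{inseparable} if the conductor of the normalization is inseparable over it. This can happen only in characteristic $2$.
\end{definition}

\begin{definition}
Let $(\sY,\mathcal A)\to\bP^1$ be a compactified, normal, ample test configuration of a normal polarized pair \cite{BHJ17}. Set
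\[
\DF=(K_{\sY/\bP^1}+\Delta_\sY)\cdot\mathcal A^n-\frac{n\mu}{n+1}\mathcal A^{n+1},
\qquad
J=\mathcal A\cdot L^n-\frac{\mathcal A^{n+1}}{n+1},
\]
where $L$ is pulled back from $Y\times\bP^1$. If $Y$ is not normal, a test configuration means a test configuration of each $Y_a$. We then add up the invariants, always using the number $\mu$ of $Y$.

The pair is \emph{K-semistable} if $\DF\geq0$ for all test configurations. Let a torus $\bT$ act on the polarized pair. The pair is \emph{uniformly K-polystable with respect to $\bT$}, with constant $\sigma>0$, if
\[
\DF(\sY,\mathcal A)\geq\sigma\inf_\xi J(\sY_\xi,\mathcal A_\xi)
\]
for all $\bT$-equivariant test configurations. Here $\xi$ runs over the rational cocharacters of $\bT$, and the twist by $\xi$ is recalled in Section~\ref{sec:functions}. For trivial $\bT$ we say \emph{uniformly K-stable}.
\end{definition}

This is the reduced uniform K-stability of \cite{His16,XZ20}. These conditions, and the constant $\sigma$, are preserved by extensions of algebraically closed fields, since a test configuration can be spread out and specialized to a general point.

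\begin{definition}
A \emph{family of polarized pairs} over a stack $T$ consists of
\begin{enumerate}
\item a flat projective morphism $f\colon X\to T$ and an $f$-ample line bundle $L$,
\item an open set $X^\circ$, Gorenstein over $T$, whose complement has codimension at least $2$ in each fiber,
\item a relative effective Cartier divisor $r_0\Delta$ on $X^\circ$, for some integer $r_0>0$, and a line bundle $r_0(K_{X/T}+\Delta)$ on $X$ extending $\omega_{X^\circ/T}^{r_0}(r_0\Delta)$.
\end{enumerate}
The geometric fibers must be polarized pairs. We assume that $n$, $\mu$ and the volume $L_t^n$ are constant. In terms of Deligne pairings, the \emph{CM line bundle} is
\[
\CM=\langle K_{X/T}+\Delta,L^n\rangle-\frac{n\mu}{n+1}\langle L^{n+1}\rangle .
\]
If $L$ is $f$-very ample and its positive powers have no higher direct images, we also set
\[
\Ch=\frac{\langle L^{n+1}\rangle}{(n+1)L_t^n}-\frac{\det f_*L}{\rk f_*L}.
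\]
\end{definition}

Both $\bQ$-line bundles commute with base change, and neither changes when $L$ is twisted by a line bundle from $T$. Replacing $L$ by a multiple rescales $\CM$ and preserves the stability conditions.

\subsection{Outline of the proof and organization of the article}

A family over a curve defines a filtration on the section ring of its geometric generic fiber. This filtration need not be finitely generated, so K-stability does not apply to it directly. In Section~\ref{sec:class} we attach to it a movable curve class $\gamma$. In Section~\ref{sec:trace} we use the Frobenius trace to approximate the filtration in degree $m$ with an error that is small compared with $1/m$. This is precise enough to control the canonical divisors of the resulting test configurations. Theorem~\ref{thm:curve} follows in Section~\ref{sec:semipos}.

In Section~\ref{sec:ample} we show that a family with small CM degree and small $J$ has small height. In Section~\ref{sec:proj} we compare this height with an ample class on a projective model of a subvariety of $M$, and apply the Nakai--Moishezon criterion.

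\section{Notation and auxiliary lemmas}

In Sections 2--6, $k$ is an uncountable algebraically closed field of characteristic $p>0$, and $q=p^e$. We write $C$ for a smooth projective curve over $k$, $\Omega$ for an algebraic closure of $k(C)$, and $F$ for the class of a fiber over $C$. Degrees and intersection numbers computed on a finite cover of $C$ are divided by the degree of the cover. We write $D_+=\max(D,0)$.

\subsection{Weights}

Let $\sV$ be a vector bundle on $C$. After a Frobenius pullback, its Harder--Narasimhan filtration has strongly semistable factors \cite[Thm 2.7]{Lan04}, and it is then compatible with all finite pullbacks. The normalized slopes give a $\bQ$-filtration of $\sV_\Omega$. Let $\wt(x)$ be the largest index of a step containing $x$. The jumping numbers, counted with multiplicity, are the \emph{weights} of $\sV$. They have the following standard properties.
\begin{itemize}
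\item[(W1)] Maps of vector bundles do not decrease $\wt$, and $\wt(x\otimes x')\geq\wt x+\wt x'$.
\item[(W2)] The weights add up to $\deg\sV$. They are all non-negative if and only if $\sV$ is nef.
\item[(W3)] If all weights exceed $w\in\bQ$, then on a finite cover there are a line bundle $A$ of degree $w$ and a generically bijective map $A^{\oplus\rk\sV}\to\sV$.
\end{itemize}
Property (W1) holds because tensor products of strongly semistable bundles are strongly semistable. Property (W3) holds because a bundle whose slopes exceed $2g(C)-1$ is globally generated.

Let $\pi\colon\sX\to C$ be a projective variety with geometrically integral generic fiber of dimension $n$, and let $\sL$ be nef on $\sX$. Let $\sG$ be a line bundle or, if $\sX$ stays normal under finite covers of $C$, a divisorial sheaf. Applying (W3) to the top step of the filtration shows that $\sG-wF$ is effective on a cover whenever $w<\wt(x)$. Hence
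\begin{equation}\label{eq:top}
\wt(x)\,(\sL^n\cdot F)\leq\sG\cdot\sL^n\qquad\text{for }0\neq x\in(\pi_*\sG)_\Omega .
\end{equation}

\subsection{Functions on valuations}\label{sec:functions}

Let $Y$ be a normal projective variety of dimension $n$ over $\Omega$ with an action of a torus $\bT$. An \emph{eigenfunction} is a nonzero $\bT$-eigenvector in $\Omega(Y)$. We consider the valuations $v=c\ord_G$, where $G$ is a prime divisor over $Y$ and $c\in\bQ_{\geq0}$. The trivial one is denoted by $v_0$. For an eigenfunction $f$ and $w\in\bQ$, put
\[
[f,w](v)=w-v(f).
\]
An \emph{FS function of level $d$} is a finite maximum $\frac1d\max_i[f_i,w_i]$. We call it \emph{nef} if it can be written with all $w_i\geq0$. The differences of FS functions form a $\bQ$-vector space $\sD$, which is closed under taking maxima. Every element of $\sD$ is a difference of nef ones, and is bounded above by a nef one.

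Elements of $\sD$ are divisors, in the following sense. Let $t$ be the coordinate on $\bP^1$ and let the $w_i\geq0$ be integers. To $\max_i[f_i,w_i]$ we attach the base point free divisor obtained by resolving the linear system spanned by the $f_it^{-w_i}$ and the $f_i$ on $Y\times\bP^1$. For rational $w_i$ we adjoin a root $t^{1/d}$ and divide intersection numbers by $d$. Extending linearly, $\sD$ becomes the space of invariant $\bQ$-Cartier divisors with no component along $t=\infty$, on equivariant models of $Y\times\bP^1$ that are products away from $t=0$, taken up to pullback; compare \cite{BJ22}.

Under this identification, $D\geq0$ means that $D$ is effective. The constant $1$ is the fiber $t=0$, the function $[f,0]$ is principal, and the bounded functions are the vertical divisors. The \emph{horizontal part} $D_Y$ is the Weil $\bQ$-divisor on $Y$ whose coefficient along $G$ is $\lim_{c\to\infty}D(c\ord_G)/c$. Any $n+1$ elements of $\sD$ have an intersection number. For nef $A$ and $B$ we have the Khovanskii--Teissier inequality $A^n\cdot B\geq(A^{n+1})^{n/(n+1)}(B^{n+1})^{1/(n+1)}$.

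Let $L$ be an invariant very ample divisor and $R_m=H^0(Y,mL)\subset\Omega(Y)$. Let $\ell$ be the maximum of $[f,0]$ over an eigenbasis of $R_1$. An \emph{FS function on $L$} is a function $\psi=\frac1m\max[f_i,w_i]$ for which the $f_i\in R_m$ have no base points. After adjoining a sufficiently divisible root of $t$, the relative ample model of $\psi$ is a normal equivariant test configuration $\sY$ with reduced central fiber. Every normal equivariant test configuration is defined by such a function \cite{BHJ17}. We have
\[
J(\psi)=\psi(v_0)L^n-\frac{\psi^{n+1}}{n+1}.
\]
The \emph{twist} $\psi_\xi$ is obtained by replacing $w_i$ with $w_i+\langle\chi_i,\xi\rangle$, where $\chi_i$ is the character of $f_i$. The number $\psi^{n+1}/((n+1)L^n)$ is the asymptotic mean weight of the test configuration. So twisting adds $\langle\beta,\xi\rangle$ to it, where $\beta$ is the barycenter of the Duistermaat--Heckman measure of $(Y,L)$.

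\subsection{Fujita approximation}

We use the following form of Fujita approximation \cite[Thm 3.5]{LM09}. Let $W_\bullet$ be a graded linear series on a projective variety of dimension $n+1$ over $\Omega$, such that $W_d$ is birational for $d\gg0$. Then the moving self-intersection of $W_d$, divided by $d^{n+1}$, tends to the volume of $W_\bullet$.

\begin{lemma}\label{lem:siu}
Let $A,B\in\sD$ be nef with $A^{n+1}>(n+1)A^n\cdot B$, and let $\varepsilon>0$. There is a nef $N\leq A-B$, whose level is a power of $p$, with $N^{n+1}\geq A^{n+1}-(n+1)A^n\cdot B-\varepsilon$.
\end{lemma}

\begin{proof}
By Siu's inequality \cite[Thm 2.2.15]{Laz04}, the volume of $A-B$ is at least $A^{n+1}-(n+1)A^n\cdot B$. The space of sections of $\lfloor d(A-B)\rfloor$ is spanned by elements $ft^{-w}$ with $f$ an eigenfunction and $[f,w]\leq d(A-B)$. Regularity at $t=\infty$ gives $w\geq0$. Let $N$ be $\frac1d\max[f,w]$ over such a basis, where $d$ is a large power of $p$, and apply Fujita approximation.
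\end{proof}

\section{The curve class of a family}\label{sec:class}

\begin{notation}\label{not:fam}
Let $\pi\colon\sX\to C$ be a normal projective variety with a fiberwise action of $\bT$. Assume that the geometric generic fiber $Y$ is normal and connected, of dimension $n$. Let $\sL$ be a linearized very ample line bundle such that all $\pi_*\sL^m$ are nef for $m\geq1$, and put $V=\sL^{n+1}$. Represent $\sL|_Y$ by an invariant divisor $L$, so that $R_m=(\pi_*\sL^m)_\Omega$. Define
\[
\tau=\sup_{m,\ 0\neq f\in R_m}\frac{\wt f}{m},
\qquad
P_j=\frac1{j!}\max_{f\in R_{j!}}[f,\wt f].
\]
The maximum may be taken over an eigenbasis adapted to the filtration. The number $\tau$ is finite by \eqref{eq:top}. By (W1), the $P_j$ form an increasing sequence of nef FS functions on $L$. They satisfy $\ell\leq P_j\leq\ell+\tau$ and $P_j(v_0)\to\tau$.
\end{notation}

\begin{lemma}\label{lem:volume}
Let $\sX'\to\sX$ be an equivariant projective birational morphism, and let $\mathcal B$ be a linearized ample line bundle on $\sX'$. Then $\mathcal B^{n+1}$ is the supremum of $N^{n+1}$ over the functions $N=\frac1d\max[f_i,w_i]$ with $f_i\in(\pi'_*\mathcal B^d)_\Omega$ and $0\leq w_i\leq\wt f_i$. In particular, $P_j^{n+1}\to V$.
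\end{lemma}

\begin{proof}
Let $W_d$ be spanned by the $ft^{-w}$ with $f\in(\pi'_*\mathcal B^d)_\Omega$ and integers $0\leq w\leq\wt f$. By (W1), this is a graded linear series. For $d\gg0$ all weights are at least $1$, so $W_d$ is birational. By (W2) and Riemann--Roch,
\[
\dim W_d=\deg\pi'_*\mathcal B^d+O(d^n)=\frac{\mathcal B^{n+1}}{(n+1)!}d^{n+1}+O(d^n).
\]
Now apply Fujita approximation. Rational $w_i$ are reduced to integral ones by taking powers of the $f_i$.
\end{proof}

For nef $D$ the sequence $P_j^n\cdot D$ is increasing and bounded. Hence
\[
\gamma(D)=\lim_jP_j^n\cdot D
\]
is a linear functional on $\sD$, and it is non-negative on effective elements. We have $\gamma(1)=L^n$ and $\gamma(P_j)\leq V$. Moreover,
\begin{equation}\label{eq:KT}
N^{n+1}\leq\gamma(N)^{n+1}/V^n\qquad\text{for every nef }N.
\end{equation}
The next lemma is the differentiability argument of \cite{BFJ09}.

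\begin{lemma}\label{lem:conv}
Let $N_i$ be nef, with $\liminf N_i^{n+1}\geq V$ and $\limsup\gamma(N_i)\leq V$. Then $N_i^{n+1}\to V$, and $N_i^n\cdot D\to\gamma(D)$ for all $D\in\sD$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:KT}. For the second we may assume that $D$ is nef. Let $\varepsilon$ be a small rational number of either sign. We claim that
\[
N_i^{n+1}+(n+1)\varepsilon N_i^n\cdot D\leq(\gamma(N_i)+\varepsilon\gamma(D))^{n+1}/V^n .
\]
For $\varepsilon>0$ this is \eqref{eq:KT} for $N_i+\varepsilon D$, and it shows that $N_i^n\cdot D$ is bounded. For $\varepsilon<0$, apply \eqref{eq:KT} to the nef functions below $N_i+\varepsilon D$ given by Lemma~\ref{lem:siu}. Now let $i\to\infty$, and then let $\varepsilon\to0$ from both sides.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $\sG$ be a linearized torsion-free sheaf of rank one on $\sX$. Let $u=\max[f_i,w_i]$, where $f_i\in(\pi_*\sG)_\Omega$ and $w_i\leq\wt f_i$. Then $\gamma(u)\leq c_1(\sG)\cdot\sL^n$.
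\end{lemma}

\begin{proof}
Twisting $\sG$ by a fiber and raising the $w_i$ by $1$ adds $L^n$ to both sides. So we may assume that $w_i\geq0$. On the blow-up of $\sG$, the bundle $\mathcal B_a=a\sL+\sO(1)$ is ample for $a\gg0$. By (W1) and Lemma~\ref{lem:volume},
\[
\mathcal B_a^{n+1}\geq(aP_j+u)^{n+1}\geq a^{n+1}P_j^{n+1}+(n+1)a^nP_j^n\cdot u .
\]
Let $j\to\infty$ and compare the coefficients of $a^n$. The blow-up is an isomorphism in codimension one on $\sX$, so $\sO(1)\cdot\sL^n=c_1(\sG)\cdot\sL^n$.
\end{proof}

For $D\geq0$ put $\gh(D)=\lim_{c\to\infty}\gamma((D-c)_+)$. For $D,D'\geq0$ we have
\[
(D-c)_++(D'-c)_+\leq(D+D'-c)_+\leq(D-\tfrac c2)_++(D'-\tfrac c2)_+ .
\]
So $\gh$ is additive and extends to a linear functional on $\sD$. Put $\gv=\gamma-\gh$. Both functionals are non-negative on effective elements, and $\gh$ vanishes on bounded functions. Also, $\gv((D-c)_+)\to0$ as $c\to\infty$.

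\begin{lemma}\label{lem:hor}
Let $\sI\neq0$ be an invariant ideal on $\sX$, and let $z\in\sD$ be the function $v\mapsto v(\sI|_Y)$. Then $\gh(z)\leq-c_1(\sI)\cdot\sL^n$. Consequently, $\gh(D)$ depends only on $D_Y$.
\end{lemma}

\begin{proof}
Let $E$ be the exceptional divisor of the blow-up of $\sI$, and let $\mathcal B_a=a\sL-E$ for $a\gg0$. Take $N$ as in Lemma~\ref{lem:volume} for $\mathcal B_a$. Then $N\leq aP_j$ for large $j$, by (W1). Also $N\leq a\ell+ac-z$, where $c\geq\tau$ is a fixed rational number. Hence $(z-ac)_+\leq aP_j-N$. By \eqref{eq:KT} and Lemma~\ref{lem:volume},
\[
\gamma((z-ac)_+)\leq aV-V^{n/(n+1)}(\mathcal B_a^{n+1})^{1/(n+1)}.
\]
The right side tends to $E\cdot\sL^n$ as $a\to\infty$, which proves the inequality.

Suppose that $D_Y=0$. Then the horizontal components of $D$ lie over an invariant closed subset of $\sX$ of codimension at least $2$. For its ideal we have $\gh(z)=0$, and $|D|$ is bounded by a multiple of $z+1$. So $\gh(D)=0$.
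\end{proof}

\section{Frobenius traces and test configurations}\label{sec:trace}

We keep Notation~\ref{not:fam}, and set $\kappa=K_{\sX/C}\cdot\sL^n$.

\subsection{Logarithmic forms}

A \emph{$p$-basis} is an $n$-tuple $x$ of eigenfunctions with
\[
\dlog x:=\dlog x_1\wedge\dots\wedge\dlog x_n\neq0 .
\]
Such tuples exist because the eigenfunctions generate $\Omega(Y)$. Fix one, $x^0$. Put $\eta=\dlog x^0$ and $K_Y=\dv\eta$, and identify a function $f$ with the form $f\eta$. For a $p$-basis $x$ and a finite set $\Xi$ of $p$-bases, set
\[
j_x=\dlog x/\eta,\qquad a_x=[j_x,0],\qquad a_\Xi=\max_{x\in\Xi}a_x .
\]
For $\theta=(x,c)$ with $c\in\bQ^n$, write $z_i=[x_i,c_i]$ and set
\[
g_\theta=\sum_i(-z_i)_+,\qquad k_\theta=a_x-\sum_i|z_i|.
\]
Note that $g_\theta$ is an FS function of level one. For a finite set $\Theta$ of such pairs, put $k_\Theta=\max_{\theta\in\Theta}k_\theta$.

\begin{lemma}\label{lem:k}
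There is a finite set $\Xi_0\ni x^0$ of $p$-bases with the following property. For every finite $\Xi\supseteq\Xi_0$ and every $\varepsilon>0$ there is a finite $\Theta\subset\Xi\times\bQ^n$ such that
\[
k_\Theta\leq a_\Xi,\qquad(k_\Theta)_Y=K_Y,\qquad\gv(a_\Xi-k_\Theta)\leq\varepsilon .
\]
\end{lemma}

\begin{proof}
The coefficient of $(k_\theta)_Y$ along a prime divisor $G$ is
\[
\ord_G\eta-\ord_G(\dlog x)-\sum_i|\ord_Gx_i|.
\]
This is at most $\ord_G\eta$, because $\dlog x$ has at most a simple pole along $G$, and has none if all the $x_i$ are units there. For $x=x^0$ equality holds outside finitely many invariant divisors $G$. For each of these, choose eigenfunctions such that $x_1$ is a uniformizer and $x_2,\dots,x_n$ restrict to a $p$-basis of $\Omega(G)$. Then equality holds along $G$. Let $\Xi_0$ consist of $x^0$ and these tuples.

Now take $\Theta=\Xi\times(\frac1b\bZ\cap[-b,b])^n$ for an integer $b>0$. Then
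\[
a_\Xi-k_\Theta\leq\frac nb+\sum_{x\in\Xi}\sum_i\big(|[x_i,0]|-b\big)_+ ,
\]
and $\gv$ of the right side tends to $0$ as $b\to\infty$.
\end{proof}

From now on all sets $\Xi$ contain $\Xi_0$, so that $a_\Xi\geq0$. Define $\Ent=\sup_\Xi\gv(a_\Xi)$. Let $\gh(K_Y)$ denote the value of $\gh$ on any element with horizontal part $K_Y$.

\subsection{Estimates for the trace}

Given a $p$-basis $x$, every $s\in\Omega(Y)$ can be written uniquely as $s=\sum_\alpha x^\alpha s_\alpha^q$, where $\alpha$ runs over $\{0,\dots,q-1\}^n$. The Frobenius trace does not depend on $x$, and it satisfies
\begin{equation}\label{eq:trace}
\Tr^e(s\,x^{-\alpha}j_x)=s_\alpha j_x .
\end{equation}
It maps $H^0(K_Y+qG)$ to $H^0(K_Y+G)$ for every Weil divisor $G$. By the uniqueness of the $s_\alpha$, it maps an eigenfunction to an eigenfunction or to zero. For $D\in\sD$, define
\[
T_q(D)=\big\{\,[\Tr^ef,\,w/q]\ :\ [f,w]\leq qD,\ \Tr^ef\neq0\,\big\}.
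\]

\begin{lemma}\label{lem:upper}
Let $u$ be the maximum of a finite subset of $T_q(D)$. For every $\Xi$ there is a finite $\Xi'\supseteq\Xi$ with $u\leq D+a_\Xi+n(a_{\Xi'}-a_\Xi)$.
\end{lemma}

\begin{proof}
For $x\in\Xi$ put $\partial_i=x_i\,\partial/\partial x_i$. When $q=p$ we have $s_0^p=\prod_i(1-\partial_i^{p-1})s$. For general $q$, the component $s_0$ is obtained by repeating this operation $e$ times. By \eqref{eq:trace}, $\Tr^ef=(f/j_x)_0\,j_x$.

Compute the finitely many given traces in this way, for all $x\in\Xi$. In the process, the $\partial_i$ are applied to finitely many eigenfunctions $s$. Whenever $\partial_is\neq0$, replacing $x_i$ by $s$ gives a $p$-basis $x'$, and $\partial_is/s=j_{x'}/j_x$. Let $\Xi'$ consist of $\Xi$ and all these $x'$.

Fix a valuation $v$. Choose $x\in\Xi$ with $a_x(v)=a_\Xi(v)$, and put $\delta=a_{\Xi'}(v)-a_\Xi(v)$. Each application of a $\partial_i$ lowers the value of $v$ by at most $\delta$. Hence, for $s=f/j_x$,
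\[
-v(s_0)\leq-\frac{v(s)}q+n(p-1)\delta\Big(\frac1p+\dots+\frac1q\Big)\leq-\frac{v(s)}q+n\delta .
\]
Therefore $[\Tr^ef,w/q](v)\leq D(v)+(1-\frac1q)a_\Xi(v)+n\delta$. This suffices, since $a_\Xi\geq0$.
\end{proof}

\begin{lemma}\label{lem:lower}
Fix $\Theta$ and $D,h\in\sD$. For $m\gg0$ there are nef functions $N_m$ with
\[
N_m^{n+1}\geq m^{n+1}V+(n+1)m^n\gamma(k_\Theta-D)-o(m^n)
\]
and with the following property. For $j\gg0$ and $q\gg0$, depending on $m$, the function $N_m$ is at most the maximum of a finite subset of $T_q(mP_j-D-h/q)$.
\end{lemma}

\begin{proof}
Put $g=\sum_{\theta\in\Theta}g_\theta$. We may enlarge $h$, so assume that $h$ is nef, $h\geq0$, and $h\geq a_x$ for all $(x,c)\in\Theta$.

\emph{Step 1.} Let $N$ be an FS function whose level divides $q$. We show that $T_q(N+g+h/q)$ has a finite subset whose maximum is at least $N+g+k_\Theta$.

Fix $\theta=(x,c)\in\Theta$, and write $q(N+g-g_\theta)$ as a maximum of functions $[s,w]$. For each of these and each $\alpha$,
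\[
[s\,x^{-\alpha}j_x,\ w-\langle\alpha,c\rangle]=[s,w]-\sum_i\alpha_iz_i+a_x\leq q(N+g)+h .
\]
By \eqref{eq:trace}, if $s_\alpha\neq0$, the corresponding element of $T_q(N+g+h/q)$ is
\[
\frac1q[x^\alpha s_\alpha^q,w]-\sum_i\frac{\alpha_i}qz_i+a_x .
\]
We have $\max_\alpha[x^\alpha s_\alpha^q,w]\geq[s,w]$. So the maximum of these elements over $\alpha$ is at least
\[
\frac1q[s,w]-\sum_i(z_i)_++a_x=\frac1q[s,w]+g_\theta+k_\theta .
\]
Taking the maximum over all $[s,w]$ and all $\theta$ proves the claim.

\emph{Step 2.} Choose a nef $Q$ of level one such that $B=Q+g+k_\Theta$ and $B'=Q+g+D$ are nef. For $m\gg0$, choose $j$ with $m^{n+1}(V-P_j^{n+1})\leq1$. Lemma~\ref{lem:siu} gives a nef function $N'_m\leq mP_j-B'-h/m$, whose level is a power of $p$, with
\[
(N_m')^{n+1}\geq m^{n+1}V-(n+1)m^n\gamma(B')-O(m^{n-1}).
\]
Lemma~\ref{lem:conv} applies to $N'_m/m$, and gives $(N'_m)^n\cdot B=m^n\gamma(B)+o(m^n)$. So $N_m=N'_m+B$ satisfies the required inequality.

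Finally, apply Step 1 to $N=N'_m+Q$. Then $N+g+k_\Theta=N_m$, and $N+g+h/q\leq mP_j-D-h/q$ for $q\geq2m$.
\end{proof}

\begin{proposition}\label{prop:entropy}
We have $\gh(K_Y)+\Ent\leq\kappa$. In particular, $\Ent$ is finite.
\end{proposition}

\begin{proof}
We need two facts about weights. The trace of the relative Frobenius of $\sX$ over $C$ gives a map of vector bundles
\begin{equation}\label{eq:reltrace}
\pi_*(\omega_{\sX/C}\otimes\sL^{qm})\longrightarrow\Fr^{e*}\pi_*(\omega_{\sX/C}\otimes\sL^m),
\end{equation}
which induces $\Tr^e$ on the geometric generic fiber. By (W1), we get the first fact: $\wt(\Tr^ef)\geq\wt(f)/q$.

The second fact is that for fixed $j$ there is a constant $c_j$ such that
\begin{equation}\label{eq:loss}
[f,w]\leq aP_j\quad\Longrightarrow\quad f\in R_a\ \text{ and }\ \wt f\geq w-c_j .
\end{equation}
To see this, adjoin a root of $t$. Consider the graded algebra generated over $\Omega[t^{1/d}]$ by the elements $f_it^{-\wt f_i}$ defining $P_j$ and by generators of $\bigoplus R_a$. Every homogeneous element $ft^{-w}$ of this algebra has $\wt f\geq w$, by (W1). If $[f,w]\leq aP_j$ and $w\in\frac1d\bZ$, then $ft^{-w}$ is integral over the algebra. The normalization is a finite module, and it agrees with the algebra after inverting $t$, since $\bigoplus R_a$ is normal. So a fixed power of $t$ multiplies the normalization into the algebra. This proves \eqref{eq:loss}.

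Choose an eigenfunction $f_0\in H^0(K_Y+lL)$ for some $l>0$, and a rational number $c\geq\tau$. Apply Lemma~\ref{lem:lower} with $D=0$ and $h=l(\ell+c)-[f_0,0]$. If $[f,w]\leq qmP_j-h$, then $[f/f_0,w]\leq(qm-l)P_j$. By \eqref{eq:loss}, $f$ lies in $H^0(K_Y+qmL)$ and has weight at least $w-c_j'$, with $c_j'$ independent of $q$. Hence $\wt(\Tr^ef)\geq(w-c'_j)/q$. Lemma~\ref{lem:compare} now gives
\[
\gamma(N_m)-c'_jL^n/q\leq\kappa+mV .
\]
Let $q\to\infty$. On the other hand, \eqref{eq:KT} and Lemma~\ref{lem:lower} give $\gamma(N_m)\geq mV+\gamma(k_\Theta)-o(1)$. Thus $\gamma(k_\Theta)\leq\kappa$ for every $\Theta$, and we conclude by Lemma~\ref{lem:k}.
\end{proof}

\subsection{The test configurations}

\begin{theorem}\label{thm:approx}
There are nef FS functions $\psi_i$ on $L$, with equivariant test configurations $\sY_i$, such that:
\begin{enumerate}
\item $\psi_i$ is the maximum of $P_i$ and an FS function, $\psi_i(v_0)\to\tau$, and $\psi_i^{n+1}\to V$;
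\item $\limsup K_{\sY_i/\bP^1}\cdot\psi_i^n\leq\kappa$;
\item if $G\subset\sX$ is an invariant horizontal prime divisor, and $G_i$ is the closure of $G_\Omega\times(\bP^1\setminus0)$ in $\sY_i$, then
\[
\limsup G_i\cdot\psi_i^n\leq\min\{G\cdot\sL^n,\ n\tau\,G_\Omega\cdot L^{n-1}\}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $i$ and $\varepsilon>0$. Choose $\Xi$ with $\gv(a_\Xi)\geq\Ent-\varepsilon$. Choose $\Theta$ as in Lemma~\ref{lem:k}, and write $k_*=k_\Theta$. Let $m$ run over large multiples of $i!$.

\emph{Step 1: approximation in degree $m$.} Apply Lemma~\ref{lem:lower} with $D=k_*$ and $h=(-k_*)_+$, taking $j\geq i$. Let $u\geq N_m$ be the resulting maximum of traces. The functions $f$ that occur satisfy $[f,w]\leq q(mP_j-k_*)+k_*$. So they lie in $H^0(K_Y+q(mL-K_Y))$, and their traces lie in $R_m$. Therefore
\[
\psi=\max(u/m,\ P_i)
\]
is an FS function on $L$, presented by elements of $R_m$. It is nef, since negative weights can be raised to $0$ without changing it.

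Lemma~\ref{lem:upper} gives $m(\psi-P_j)\leq(a_\Xi-k_*)+n(a_{\Xi'}-a_\Xi)$. The left side is bounded, so $\gamma$ and $\gv$ agree on it. Together with $m\psi\geq N_m$, this gives
\begin{equation}\label{eq:rate}
\psi^{n+1}\geq V-o(1/m),\qquad
\gamma(\psi)\leq V+\frac{(n+1)\varepsilon}m,\qquad
\psi(v_0)\leq\tau-\frac{k_*(v_0)}m .
\end{equation}

\emph{Step 2: the canonical divisor as a trace.} Let $\sY$ be the test configuration of $\psi$, after adjoining a root of $t$ that makes the weights integral and the central fiber reduced. The divisor $A=m\psi+1$ is ample, Cartier and globally generated on $\sY$. The form $\eta\wedge\dlog t^{1/d}$ identifies $\sO(K_{\sY/\bP^1})$ with $\omega_\sY(\sY_0+\sY_\infty)$. The Frobenius trace
\[
\Fr^e_*\sO(K_{\sY/\bP^1})\longrightarrow\sO(K_{\sY/\bP^1})
\]
is surjective in codimension one, because $\sY_0+\sY_\infty$ is reduced. It sends a homogeneous element $ft^{-w}$ to $\Tr^e(f)t^{-w/q}$ or to $0$.

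As in \cite{Sch14}, for $e\gg0$ the source twisted by $(n+2)A$ is $0$-regular with respect to $A$, by Serre vanishing. Hence it is globally generated. So $K_{\sY/\bP^1}+(n+2)A$ is generated in codimension one by traces of homogeneous global sections $ft^{-w}$ of $K_{\sY/\bP^1}+q(n+2)A$. These sections have $w\geq0$. Multiplying them by a fixed homogeneous section of $aA-K_{\sY/\bP^1}$, for some large $a$, shows that $[f,w]\leq q(n+2)A+B$, where $B\in\sD$ does not depend on $q$.

We obtain a nef function $u'$, the maximum of a finite subset of $T_q((n+2)A+B/q)$, such that $D=u'-(n+2)A$ pushes forward to $K_{\sY/\bP^1}$ on $\sY$. By the projection formula and Lemma~\ref{lem:upper}, for $q\gg0$ we have
\begin{equation}\label{eq:D}
D\cdot\psi^n=K_{\sY/\bP^1}\cdot\psi^n,\qquad D_Y=K_Y,\qquad\gv((D-a_\Xi)_+)\leq(n+1)\varepsilon .
\end{equation}

\emph{Step 3: the estimate.} Fix a nef $Q\geq0$ with $Q_Y+K_Y\geq0$, independently of the choices above. Put $Q'=Q+n+2$, $Z=(D+Q')_+$ and $b=(n+2)m$. Then $b\psi+Z=\max(u'+Q,\,b\psi)$ is nef. We have $Z_Y=K_Y+Q_Y$ and $Z\leq a_\Xi+Q'+(D-a_\Xi)_+$. So \eqref{eq:D} and Proposition~\ref{prop:entropy} give
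\[
\gamma(Z)\leq\kappa+\gamma(Q')+(n+1)\varepsilon .
\]
For rational $0<s<1$, the function $\psi'=\psi+sZ/b=(1-s)\psi+s(\psi+Z/b)$ is nef. Since $Z\geq0$,
\[
(\psi')^{n+1}-\psi^{n+1}=\frac sb\sum_{l=0}^nZ\cdot(\psi')^l\psi^{n-l}\geq(n+1)(1-s)^n\,\frac sb\,Z\cdot\psi^n .
\]
Bound $(\psi')^{n+1}$ from above by \eqref{eq:KT}, and use \eqref{eq:rate}. Letting $m\to\infty$ gives
\[
(1-s)^n\limsup_mZ\cdot\psi^n\leq\kappa+\gamma(Q')+(n+1)\varepsilon+\frac{(n+1)(n+2)\varepsilon}s .
\]
Moreover, $D\cdot\psi^n\leq(Z-Q')\cdot\psi^n$, and $Q'\cdot\psi^n\to\gamma(Q')$ by Lemma~\ref{lem:conv}.

Choose first $s$ small, then $\varepsilon$ small, then $m$ large. We obtain $\psi_i$ with
\[
K_{\sY_i/\bP^1}\cdot\psi_i^n\leq\kappa+\tfrac1i,\quad
\psi_i^{n+1}\geq V-\tfrac1i,\quad
\gamma(\psi_i)\leq V+\tfrac1i,\quad
\psi_i(v_0)\leq\tau+\tfrac1i .
\]
This proves (2). By Lemma~\ref{lem:conv} it also proves (1), and shows that $\psi_i^n\to\gamma$.

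\emph{Step 4: the boundary.} Let $z$ be the function attached to the ideal of $G$. For every $c$, the divisor $(z-c)_+$ is effective with horizontal part $G_\Omega$. So $G_i\cdot\psi_i^n\leq(z-c)_+\cdot\psi_i^n$. Letting $i\to\infty$ and then $c\to\infty$, we get $\limsup G_i\cdot\psi_i^n\leq\gh(z)$. This is at most $G\cdot\sL^n$ by Lemma~\ref{lem:hor}.

Finally, $\psi_i\leq\ell+\psi_i(v_0)$. Both sides are nef and their difference is vertical. Hence $G_i\cdot\psi_i^n\leq n\psi_i(v_0)\,G_\Omega\cdot L^{n-1}$, which completes (3).
\end{proof}

\section{Semi-positivity}\label{sec:semipos}

Let $f\colon X\to C$ be a family of polarized pairs with a fiberwise action of $\bT$, and let $(Y,\Delta;L)$ be its geometric generic fiber. Pass to a finite cover of $C$ over which the normalization of $Y$, its components, the components of the $\Delta_a$, and the involution of the conductor over the separable nodes are all defined.

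The normalization of $X$ is then a disjoint union of varieties $\pi_a\colon\sX_a\to C$ with geometric generic fibers $Y_a$. The pullback of $K_{X/C}+\Delta$ is $K_{\sX_a/C}+\Delta_a$, where $\Delta_a$ is effective and horizontal. The morphism $\pi_a$ is smooth at the generic points of its fibers. So, by Serre's criterion, $\sX_a$ stays normal under further finite covers of $C$.

Let $\tau_a$ be the number $\tau$ of Notation~\ref{not:fam} for $(\sX_a,L)$. Put
\[
J_a=\tau_a\,(L^n\cdot Y_a)-\frac{L^{n+1}\cdot\sX_a}{n+1}\geq0,\qquad J(X/C)=\sum_aJ_a .
\]
For a cocharacter $\xi$ of $\bT$, the \emph{twist} $X_\xi$ is obtained by regluing $X$ around one point of $C$ by $\xi$ of a local parameter. It has the same generic fiber as $X$. The weights in the $\chi$-eigenspaces of the $\pi_{a*}L^m$ are shifted by $\langle\chi,\xi\rangle$. Twists by rational $\xi$ are defined on finite covers.

\begin{proposition}\label{prop:nef}
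Assume that $Y$ is K-semistable. Then $\deg\CM\geq0$, and this degree is the same for all twists of $X$. For every component $G$ of $\Delta_a$,
\begin{equation}\label{eq:boundary}
\coeff_G(\Delta_a)\ G\cdot(L-\tau_aF)^n\leq\deg\CM .
\end{equation}
\end{proposition}

\begin{proof}[Proofs of Proposition~\ref{prop:nef} and Theorem~\ref{thm:curve}]
We may extend $k$, add fibers to $L$, and replace $L$ by a multiple, rescaling $\sigma$ accordingly. So assume that each $(\sX_a,L)$ is as in Notation~\ref{not:fam}. Let $\psi_i=(\psi_{a,i})_a$ be the test configurations of Theorem~\ref{thm:approx}. We have
\[
\deg\CM=\sum_a\Big((K_{\sX_a/C}+\Delta_a)\cdot L^n-\frac{n\mu}{n+1}L^{n+1}\cdot\sX_a\Big).
\]
Compare this with $\DF(\psi_i)$ term by term. For any chosen component $G$, Theorem~\ref{thm:approx} gives
\begin{equation}\label{eq:DFCM}
\limsup_i\DF(\psi_i)\leq\deg\CM-\coeff_G(\Delta_a)\big(G\cdot(L-\tau_aF)^n\big)_+ .
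\end{equation}
The last term is omitted if there is no boundary. Since $\DF(\psi_i)\geq0$, we get $\deg\CM\geq0$ and \eqref{eq:boundary}. The CM degree of $X_\xi$ is an affine function of $\xi$. It is non-negative for all $\xi$, so it is constant. This proves the proposition.

For the theorem, let $\beta_a$ be the barycenter for $Y_a$. Put
\[
\Phi_i(\xi)=\sum_a\Big(\big((P_{a,i})_\xi(v_0)-\langle\beta_a,\xi\rangle\big)(L^n\cdot Y_a)-\frac{L^{n+1}\cdot\sX_a}{n+1}\Big).
\]
By Theorem~\ref{thm:approx}(1), $J((\psi_i)_\xi)\geq\Phi_i(\xi)-o(1)$, uniformly in $\xi$. The functions $\Phi_i$ are convex, and they increase to the finite convex function $\xi\mapsto J(X_\xi/C)$.

Each $\beta_a$ lies in the relative interior of the moment polytope of $Y_a$. So $\Phi_1$ tends to infinity with $\xi$, modulo the cocharacters acting trivially on $Y$, along which all the $\Phi_i$ are constant. By Dini's theorem, $\inf\Phi_i\to\inf_\xi J(X_\xi/C)$. Now use $\DF(\psi_i)\geq\sigma\inf_\xi J((\psi_i)_\xi)$ and \eqref{eq:DFCM}.
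\end{proof}

\section{Ampleness}\label{sec:ample}

In this section $L$ is relatively very ample, and its positive powers have no higher direct images. For a family $f\colon X\to C$, let $w_0$ be the smallest weight of $f_*L$. Then $L_0=L-w_0F$ is nef. Define the \emph{height} of the family by
\[
h=L_0^{n+1}+\Delta\cdot L_0^n\geq0 .
\]

\begin{proposition}\label{prop:height}
Fix a K-semistable polarized pair $(Y,\Delta;L)$. Consider a sequence of families over curves whose geometric generic fibers are base changes of it. Assume that $h>0$, and that along the sequence $\deg\CM=o(h)$ and $J(X/C)=o(h)$. Then:
\begin{enumerate}
\item there is $c>0$ such that $\deg\Ch\geq ch$ for all but finitely many members;
\item $Y$ has an inseparable node.
\end{enumerate}
\end{proposition}

\begin{proof}
All ranks and implied constants below depend only on the fixed pair. We pass to finite covers freely. Normalize $L=L_0$, and put $\sV=f_*L$. By \eqref{eq:top}, $0\leq\tau_a\leq O(h)$. So the weights of $\sV$ lie in $[0,O(h)]$.

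\emph{Step 1: $L-(\tau_a-o(h))F$ is nef on $\sX_a$.} Let $\Gamma\subset\sX_a$ be a horizontal curve. After a finite cover we may assume that it is a section. We must bound $\tau_a-L\cdot\Gamma$ uniformly in $\Gamma$, so assume that $L\cdot\Gamma\leq\tau_a$.

Let $\sV'$ be the kernel of $\sV\to L|_\Gamma$. Its degree is at least $-O(h)$ and its weights are at most $O(h)$. So all its weights are $O(h)$. Blow up the base ideal of $\sV'$ on $\sX_a$, and let $E$ be the exceptional divisor. For a suitable constant $c_0$, both $A=L+c_0hF$ and $A-E$ are nef. Their mixed intersection numbers lie between $0$ and $A^{n+1}=O(h)$. Hence $E^{n+1}=O(h)$.

The base locus is the preimage of a section of $\bP(\sV)$ under a finite map. So it has dimension one, and $-(-E)^n$ pushes forward to an effective cycle on it, of some degree $d\geq1$ over $C$. For an integer $b\geq2$ we get
\[
\Big(L-\tau_aF-\frac Eb\Big)^{n+1}=-(n+1)J_a+\frac{(n+1)d}{b^n}(\tau_a-L\cdot\Gamma)+\frac{O(h)}{b^{n+1}} .
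\]
The left side is at most $0$. Indeed, $L-E/b$ is ample over $C$, and the direct image of its $m$-th multiple embeds in $\pi_{a*}L^m$, whose weights are at most $m\tau_a$. Thus $\tau_a-L\cdot\Gamma\leq b^nJ_a+O(h/b)$. Since $J_a=o(h)$ and $b$ is arbitrary, Step 1 follows.

\emph{Step 2: proof of (1).} Let $G$ be a component of $\Delta_a$. Step 1 and \eqref{eq:boundary} give
\[
\frac{G\cdot L^n}{n\,G\cdot L^{n-1}\cdot F}=\tau_a+o(h).
\]
The left side depends only on the image of $G$ in $X$. As $Y$ is connected and $S_2$, it is connected in codimension one. Applying the formula to the components of the conductor shows that all the $\tau_a$ agree up to $o(h)$.

So there is a rational number $w$ such that $L'=L-wF$ is ample on $X$ and $\tau_a-w=o(h)$ for all $a$. Then
\begin{equation}\label{eq:small}
(L')^{n+1}\cdot\sX_a=o(h),\qquad G\cdot(L')^n=o(h)\quad\text{for all }G\subseteq\Delta_a .
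\end{equation}
Substituting $L=L'+wF$ in the definition of $h$ gives $w\geq c_1h$ eventually, for a constant $c_1>0$. The weights of $f_*L'$ are at most $o(h)$, and one of them is $-w$. Therefore
\begin{equation}\label{eq:negative}
\deg f_*L'\leq-c_1h+o(h).
\end{equation}
Computing $\Ch$ with $L'$ proves (1).

\emph{Step 3: the weights of $\pi_{a*}L'$ are at least $-o(h)$.} From now on write $L$ for $L'$. Let $N_b\subseteq H^0(Y_a,K+bL)$ be the image of $H^0(Y_a,K+qbL)$ under $\Tr^e$, for $e\gg0$. Then $H^0(Y_a,L)\cdot N_b\subseteq N_{b+1}$. The regularity argument from Step 2 of Theorem~\ref{thm:approx} shows that $N_{n+1}$ generates $K+(n+1)L$ in codimension one.

On a finite cover, $N_b$ is the generic fiber of a saturated subbundle $\sN_b$ of $\pi_{a*}(\omega_{\sX_a/C}\otimes L^b)$. This subbundle is nef, because the source of \eqref{eq:reltrace} is globally generated for $q\gg0$.

Put $\kappa_a=K_{\sX_a/C}\cdot L^n$. By \eqref{eq:top}, \eqref{eq:small} and the nefness of $\sN_{n+1}$, we have $\kappa_a\geq-o(h)$. On the other hand,
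\[
\sum_a\kappa_a\leq(K_{X/C}+\Delta)\cdot L^n=\deg\CM+o(h)=o(h).
\]
So $\kappa_a=o(h)$. By \eqref{eq:top}, the weights of $\sN_{n+1}$, of $\sN_{n+2}$ and of $\mathcal W=\pi_{a*}(\omega_{\sX_a/C}^{[2]}\otimes L^{2n+3})$ are at most $o(h)$. Let $\sK$ be the kernel of
\[
\Hom(\sN_{n+1},\sN_{n+2})\to\Hom(\sN_{n+1}^{\otimes2},\mathcal W),\qquad
u\mapsto\big(x\otimes x'\mapsto x\,u(x')-x'u(x)\big).
\]
The source has weights $o(h)$, and the target has weights at most $o(h)$. Hence $\deg\sK\geq-o(h)$, and all weights of $\sK$ are $o(h)$.

An element of $\sK_\Omega$ is multiplication by a rational section of $L$. This section is regular, because $N_{n+1}$ generates in codimension one and $Y_a$ is normal. So $\sK_\Omega=H^0(Y_a,L)$.

It remains to bound the poles along the fibers. By (W3), there is a nonzero map $x$ to $\sN_{n+1}$ from a line bundle of degree at least $-o(h)$. It defines an effective divisor in the class $K_{\sX_a/C}+(n+1)L+o(h)F$. So the vertical part $B$ of this divisor has $B\cdot L^n=o(h)$. Every component of $B$ has $L$-degree at least one. Hence $B\leq\pi_a^*\mathfrak d$ for a divisor $\mathfrak d$ of degree $o(h)$. If $u$ is a local section of $\sK$, then $ux$ is regular, so the poles of $u$ are bounded by $B$. We obtain a generically bijective map $\sK(-\mathfrak d)\to\pi_{a*}L$, and Step 3 follows.

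\emph{Step 4: proof of (2).} Suppose that all nodes are separable. Let $\bar G$ be the normalization of the conductor of $\coprod\sX_a$, with its involution $\iota$. The scheme $X$ is $S_2$, and it is regular at the generic points of the fibers. So a section on the normalization descends to $X$ if and only if its restriction to $\bar G$ is $\iota$-invariant. That is, $f_*L$ is the kernel of
\[
\bigoplus_a\pi_{a*}L\longrightarrow\pi_*(L|_{\bar G}),\qquad s\mapsto s|_{\bar G}-\iota^*(s|_{\bar G}).
\]
The weights of the target are at most $o(h)$, by \eqref{eq:top} and \eqref{eq:small}. With Step 3 this gives $\deg f_*L\geq-o(h)$, which contradicts \eqref{eq:negative}.
\end{proof}

The next lemma is a version of Koll\'ar's ampleness lemma \cite{Kol90}, stated in terms of heights.

\begin{lemma}\label{lem:ample}
Let $Z$ be a projective variety with an ample divisor $H$. Let $Z^\circ\to Z$ be a quasi-finite dominant morphism from a variety that carries a family of polarized pairs, with finite isomorphism classes of fibers. After shrinking $Z^\circ$, there is a constant $c$ with the following property. Let $C\dashrightarrow Z^\circ$ be a rational map from a smooth projective curve, possibly defined over a larger algebraically closed field. Then $H\cdot C\leq ch$ for every family over $C$ that extends the induced generic fiber.
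\end{lemma}

\begin{proof}
Shrink $Z^\circ$ so that the closure of $r_0\Delta$ is flat and has no fiberwise components outside $r_0\Delta_t$. Let $W$ be the frame bundle of $f_*L$ over $Z^\circ$. A frame embeds the fiber in a projective space. Taking its $d$-th Hilbert point, for a fixed $d\gg0$, and the Chow form of $r_0\Delta$ defines a morphism $\Phi$ from $W$ to a projective space $P$. The projection $W\to Z$ takes finitely many values on each fiber of $\Phi$.

We claim that $H\cdot C\leq c'\deg\Phi^*\sO(1)$ for all rational maps $C\dashrightarrow W$. The closure of the image of $W$ in $P\times Z$ is generically finite over its image in $P$. So $\sO(1)$ is big on it, and $c'\sO(1)-H$ is $\bQ$-linearly equivalent to an effective divisor for some $c'$. This proves the claim for curves that are not contained in a certain proper closed subset of $W$. The same argument applies to each component of that subset, and we conclude by Noetherian induction.

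Now take a family over $C$ and a rational number $\delta>0$. By (W3), on a finite cover the nef bundle $L''=L_0+\delta F$ has global sections that form a frame of the generic fiber. This gives a rational map $C\dashrightarrow W$. The degree of the Hilbert point is at most $\deg f_*(L'')^d$, which is $O(h+\delta)$ by \eqref{eq:top}.

The degree of the Chow form is at most the top self-intersection of $\sO(1)$ on the closure of the generic fiber of $r_0\Delta$ in the trivial projective bundle. On a common model, $\sO(1)$ is $L''$ minus an effective divisor, and both are nef. So this degree is at most $r_0\Delta\cdot(L'')^n=O(h+\delta)$. Let $\delta\to0$.
\end{proof}

\section{Projectivity}\label{sec:proj}

\subsection{Descending line bundles and lifting curves}

\begin{lemma}\label{lem:descent}
Under the assumptions of Theorem~\ref{thm:main}, a multiple of $\CM$ descends to $M$. If the stabilizers are finite, a multiple of every line bundle on $\sM$ descends.
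\end{lemma}

\begin{proof}
The closed points of $\sM$ have positive characteristic. A one-parameter subgroup of a geometric stabilizer at such a point gives two maps $\bP^1\to B\mathbb G_m\to\sM$, defined by $\sO(1)$ and $\sO(-1)$. The degrees of $\CM$ on them are opposite, and both are non-negative by Proposition~\ref{prop:nef}. So the character of the stabilizer on $\CM$ is trivial on a maximal torus, and hence has finite order. If the stabilizer is finite, all its characters have finite order.

Thus a power of the line bundle in question is trivial on the residual gerbe of the closed point over any given closed point $x\in M$. By adequacy \cite{Alp14}, a power of a trivializing section lifts to the preimage of an affine \'etale neighborhood of $x$. The zero locus of the lift is closed and misses the closed point over $x$. So its image in the neighborhood is closed and misses $x$. By quasi-compactness, a fixed power of the line bundle is trivial \'etale locally on $M$, and so it descends.
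\end{proof}

\begin{lemma}\label{lem:lift}
Let $M$ be proper over $k$, and let $C\to M$ be a morphism from a smooth projective curve. Let $u\in U(\Omega)$ lie over its generic point and be fixed by a torus $\bT\subseteq\GL_r$. After a finite cover of $C$, the point $u$ extends to a lift $C\to\sM$ whose family has a fiberwise action of $\bT$.
\end{lemma}

\begin{proof}
Let $Z(\bT)$ be the centralizer of $\bT$. For an affine variety $W$ with an action of $\GL_r$, the map $W^{\bT}/\!\!/Z(\bT)\to W/\!\!/\GL_r$ is finite. This is \cite[Thm 1.1]{BGM19}, since $\bT$ is completely reducible in $\GL_r$ and $Z(\bT)$ has finite index in the normalizer. Applying it \'etale locally on $M$ shows that the adequate moduli space $M_\bT$ of $[U^\bT_{\mathrm{red}}/Z(\bT)]$ is finite over $M$. So, after a finite cover, $u$ defines a morphism $C\to M_\bT$.

This morphism lifts to the stack away from finitely many points. An adequate moduli space satisfies the existence part of the valuative criterion after a finite extension of the fraction field \cite[Thm A.8]{AHH23}. Take a normal extension of $k(C)$ that contains the finitely many extensions needed. Then the lift extends at every point of the corresponding cover, and the local extensions glue.
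\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Replace $L$ by a multiple as in Section~\ref{sec:ample}. By Lemma~\ref{lem:descent}, we may regard $\CM$, and in case (2) also $\Ch$, as $\bQ$-line bundles on $M$.

\emph{Reduction to a field.} We prove the following on each closed fiber of $M'\to S$: the class $\CM$ is nef; in case (1) it is ample; and in case (2) the class $\CM+\varepsilon\Ch$ is ample for all small $\varepsilon>0$.

This suffices. Ampleness on the fibers of a proper morphism is an open condition, and it implies relative ampleness. In case (2), the nefness of $\CM$ lets us decrease $\varepsilon$ on every closed fiber, so by quasi-compactness one value works over all of $S$.

Adequate moduli spaces commute with base change up to finite universal homeomorphisms \cite{Alp14}. So we may assume that $M=M'$ is proper over an uncountable algebraically closed field $k$ of characteristic $p$. Lemma~\ref{lem:lift} with trivial $\bT$ and Proposition~\ref{prop:nef} show that $\CM$ is nef on $M$.

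\emph{Generic curves.} Let $M_1\subseteq M$ be an integral closed subspace of positive dimension. By Chow's lemma there is a birational morphism $Z\to M_1$ from a projective variety. Fix an ample divisor $H$ on $Z$. A \emph{generic curve} is a non-constant map from a smooth projective curve to $Z$, defined over an algebraically closed extension of $k$, whose generic point maps to the generic point of $Z$.

A divisor that is non-negative on all generic curves is pseudo-effective. Indeed, the pseudo-effective cone is dual to the cone spanned by complete intersections of very ample divisors on birational models, in any characteristic \cite[Thm 2.22]{FL17}. The generic such complete intersections are generic curves.

Choose a point $u$ of $U$ in the closed orbit over the geometric generic point of $Z$. After conjugation, a maximal torus $\bT$ of its stabilizer is defined over $k$. Let $Y$ be the polarized pair at $u$, and let $\sigma$ be its constant. Spreading out $u$ gives a variety $Z^\circ$ as in Lemma~\ref{lem:ample}.

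Suppose that there is a sequence of generic curves with $\CM\cdot C=o(H\cdot C)$. By Lemma~\ref{lem:lift}, these curves carry families with a $\bT$-action, whose geometric generic fibers are base changes of $Y$. By Theorem~\ref{thm:curve} and Proposition~\ref{prop:nef}, we can twist the families so that $J(X/C)=o(H\cdot C)$, without changing the CM degree or the generic fiber. By Lemma~\ref{lem:ample}, $H\cdot C\leq ch$ for the twisted families. So Proposition~\ref{prop:height} applies to them.

\emph{Case (1).} By Proposition~\ref{prop:height}(2), no such sequence exists. So for some $\delta>0$, the class $\CM-\delta H$ is non-negative on all generic curves. Hence $\CM$ is big on $Z$. It is also nef, so its top self-intersection on $M_1$ is positive. By the Nakai--Moishezon criterion for algebraic spaces \cite[3.11]{Kol90}, $\CM$ is ample.

\emph{Case (2).} Here $\bT$ is trivial and no twist is made. By Proposition~\ref{prop:height}(1), there is $\delta>0$ such that every generic curve with $\CM\cdot C\leq\delta H\cdot C$ satisfies $\Ch\cdot C\geq\delta H\cdot C$. Also, $|\Ch\cdot C|$ is bounded by a constant multiple of $H\cdot C$. It follows that $\CM+\varepsilon\Ch$ is big on $Z$ for all small $\varepsilon>0$.

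We now show by Noetherian induction that $\CM+\varepsilon\Ch$ is ample on $M_1$ for all small $\varepsilon>0$. Fix $\varepsilon_0$ for which it is big on $Z$. There is a proper closed subset $M_2\subset M_1$ such that this class is big on every subvariety of $M_1$ not contained in $M_2$. Since $\CM$ is nef, the same holds for all $0<\varepsilon\leq\varepsilon_0$. By induction, $\CM+\varepsilon\Ch$ is ample on $M_2$ for all small $\varepsilon$. It is then big on every subvariety of $M_1$. In particular it is nef, and the Nakai--Moishezon criterion applies again. \qed

\subsection{Stable pairs}

The following criterion is due to Odaka, Odaka--Sano, Dervan and Boucksom--Hisamoto--Jonsson in characteristic $0$; see \cite[\S9]{BHJ17}. We recall the argument to show that it needs no resolution of singularities.

\begin{proposition}\label{prop:alpha}
Let $(Y,\Delta;L)$ be a polarized pair with $K_Y+\Delta\equiv\mu L$. Let $\alpha\geq0$ be such that $(Y_a,\Delta_a+\alpha D)$ is log canonical for all $a$ and all effective $D\sim_\bQ L|_{Y_a}$. If $\alpha+n\mu/(n+1)>0$, then the pair is uniformly K-stable.
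\end{proposition}

\begin{proof}
We may assume that $Y$ is normal and $L$ is very ample. Let $\psi$ define a test configuration $\sY$. The numbers $c_i=(\psi-\ell)\cdot\ell^{n-i}\psi^i$ are non-increasing in $i$, by the Hodge index theorem. We have $J=c_0-\frac1{n+1}\sum_ic_i$. So $I=c_0-c_n$ satisfies
\[
\frac I{n+1}\leq J\leq\frac{nI}{n+1}.
\]
Write $\sY_0=\sum b_EE$. Put $m_E=b_EE\cdot\psi^n$, and let $v_E$ be the restriction of $\ord_E/b_E$ to $Y$. Let $A$ be the log discrepancy function of $(Y,\Delta)$. The valuation $\ord_E$ is monomial in $t$ and in local coordinates at the divisor defining $v_E$. So the discrepancy of $E$ with respect to $(Y,\Delta)\times\bP^1$ is $b_EA(v_E)+b_E-1$. Hence
\[
\DF\geq\sum_Em_EA(v_E)+\mu(I-J).
\]
A section of maximal weight in the presentation of $\psi$ gives an effective $D\sim_\bQ L$ with $v(D)\geq\psi(v_0)-(\psi-\ell)(v)$ for all $v$. Since $A(v)\geq\alpha v(D)$, we get $\sum m_EA(v_E)\geq\alpha I$.

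Therefore $\DF\geq(\alpha+\frac\mu{n+1})I$ if $\mu\geq0$, and $\DF\geq(\alpha+\frac{n\mu}{n+1})I$ if $\mu<0$. In both cases the coefficient is positive, and $I\geq J$.
\end{proof}

For smooth $Y$ with $\Delta=0$ one can take $\alpha>0$, since the multiplicities of the divisors $D$ are bounded.

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Stable pairs satisfy Proposition~\ref{prop:alpha} with $\alpha=0$ and $\mu>0$. So Theorem~\ref{thm:main}(2) applies. The stack of stable surfaces over $\bZ[1/30]$ is of finite type with finite diagonal \cite[Cor 10.2]{BMP23}. It is the quotient by $\GL_r$ of the space of frames of a pluricanonical direct image, on each of its finitely many connected components.
\end{proof}

\begin{example}\label{ex:two}
Let $p=2$, and let $A$ be the square of a supersingular elliptic curve. Its subgroups isomorphic to $\alpha_2$ are parametrized by $\bP^1$. They give Moret-Bailly's pencil of purely inseparable double covers $A\to A_s$ \cite{MB81}. Let $H\subset A$ be a smooth ample curve, and let $o$ be a point on a smooth curve $\Gamma$ of genus $2$.

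Let $X_s$ have the same underlying space as $A\times\Gamma$, with the functions whose restriction to $A\times o$ comes from $A_s$. Along $A_s$ it has local equation $u^2=aw^2$, where $w$ is a parameter at $o$ and $\sqrt a$ generates $\sO_A$ over $\sO_{A_s}$. So the $X_s$ form a flat Gorenstein family over $\bP^1$, with inseparable nodes. The divisor $2H\times\Gamma$ descends to a relative Cartier divisor. With $\Delta=\frac12H\times\Gamma$ we obtain a family of stable pairs.

The normalization is the constant family $(A\times\Gamma,\ A\times o+\frac12H\times\Gamma)$. Hence $\deg\CM=0$. An isomorphism between two fibers induces an automorphism of $(A,H)$ that matches the two quotients, and there are only finitely many automorphisms of $(A,H)$. So the isomorphism classes of the fibers are finite, while $\CM$ is not ample.
\end{example}

\end{document}
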